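\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title[Growth of anisotropic minimal graphs]{Superexponential growth and blow-up of anisotropic minimal graphs in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an entire anisotropic minimal graph over $\R^4$ whose maximum and minimum over $B_r$ both have modulus between $\exp(cr^{3-\sqrt2})$ and $\exp(Cr^{3-\sqrt2})$. The anisotropic version of the polynomial growth conjecture of Bombieri and Giusti is therefore false in the first dimension in which nonlinear entire solutions exist. For arbitrarily small perturbations of the integrand, the same construction gives complete minimal graphs over proper subdomains of $\R^4$.
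\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the behavior at infinity of graphs that minimize
$$A_\Phi(\Sigma)=\int_\Sigma\Phi(\nu)\,dA$$
among oriented hypersurfaces $\Sigma\subset\R^{n+1}$ with unit normal $\nu$. The integrand $\Phi$ is always uniformly elliptic. That is, it is one-homogeneous, it is smooth and positive away from the origin, and its sublevel sets are uniformly convex.

For the area functional, nonlinear entire minimal graphs exist exactly when $n\ge8$ \cite{BDG}. Bombieri and Giusti \cite{BG} conjectured that all of them have polynomial growth. This is still open; see Simon \cite{S3} for results under hypotheses on the tangent cone at infinity. For general integrands, entire minimal graphs are flat when $n=2$ (Jenkins \cite{J}) and $n=3$ (Simon \cite{S2}). Nonlinear examples were found by Mooney \cite{M} for $n=6$ and by Mooney and Yang \cite{MY2} for $n=4$. The latter grow like $r^{1+\mu}$, where $\mu\in(0,1/2)$ depends on $\Phi$. More recent work gives examples over other Lawson cones \cite{LC}, a lower bound on the growth of nonlinear solutions \cite{Y1}, and the Bernstein theorem for $n\le 7$ and integrands $C^2$-close to area \cite{CL}.

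These results leave open whether the equation limits the growth of its entire solutions. We show that polynomial growth fails as soon as the Bernstein theorem does.

\begin{thm}\label{Main}
There exist an even, uniformly elliptic integrand $\Phi$ on $\R^5$, a smooth function $u:\R^4\to\R$ whose graph minimizes $A_\Phi$, and constants $c,C>0$ such that
$$\exp\big(c\,r^{3-\sqrt2}\big)\le\sup_{B_r}u=-\inf_{B_r}u\le\exp\big(C\,r^{3-\sqrt2}\big)$$
for all large $r$.
\end{thm}

\noindent The dimension is optimal by \cite{J} and \cite{S2}.

A related question arises in \cite{S3} and is discussed in \cite[Section 6.2]{MY2}. Limits of solutions to Dirichlet problems on large balls are complete graphs, and a separate argument is needed to see that they are entire. Our second result shows that such a limit can fail to be entire.

\begin{thm}\label{Second}
There is a smooth family of even, uniformly elliptic integrands $\Phi_\eta$, with $\Phi_0=\Phi$, that has the following property. For each small $\eta>0$ there exist a domain $\Omega\subsetneq\R^4$ and $u\in C^\infty(\Omega)$ such that $|u|\to\infty$ at every point of $\partial\Omega$, and the graph of $u$ is a component of a boundary that minimizes $A_{\Phi_\eta}$ in $\R^5$. In particular, this graph is complete but not entire.
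\end{thm}

Our starting point is the method of \cite{MY1} and \cite{MY2}. There the two sides of the cone
$$C_{11}=\{|x|=|y|\}\subset\R^2\times\R^2,$$
which was first shown to minimize an elliptic functional by Morgan \cite{Mor}, are foliated by minimizers that approach it at the rate $r^{-\mu}$. The leaves are then perturbed and stacked to make barriers. We work at the endpoint $\mu=1/2$, where the leaves typically approach the cone at the rate $r^{-1/2}\log r$.

The first step is to tune the integrand so that the logarithm disappears. The cone is then minimizing, but neither strictly stable nor strictly minimizing in the sense of Hardt and Simon \cite{HS}, and moving from one leaf to another costs no energy.

The second step is to twist the leaves by a Jacobi field that breaks their rotational symmetry. We arrange that the twist lowers the energy of large leaves. In a ball of radius $R$ this gain competes with a cutoff cost proportional to $1/\log R$, so the preferred leaf has size a power of $\log R$. The same competition makes weakly coupled bound states in the plane exponentially wide \cite{BS}.

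The last step is to solve the Dirichlet problem with twisted boundary data. The mechanism above suggests that the level set at height $z$ lies at distance about $(\log|z|)^{1/(3-\sqrt2)}$ from the origin. We do not have a globally ordered pair of barriers as in \cite{BDG} and \cite{MY2}. Instead we combine local barriers with a blow-down argument, and we show that the limit is entire by a calibration argument.

The paper is organized as follows. Section \ref{Fol} constructs the foliation and the twist, Section \ref{Int} fixes the integrands, and Section \ref{Bar} constructs the barriers. The theorems are proved in Section \ref{Pf}. Section \ref{Disc} describes what remains open, which includes the case of the area functional.

\section{Foliation}\label{Fol}
We write $X=(x,y)\in\R^4$ and $r=|X|$. We let $\alpha_1,\alpha_2$ be the polar angles of $x,y$, and we put $\alpha=\alpha_1-\alpha_2$. Throughout,
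$$\beta=1/\sqrt2,\qquad\gamma=3-2\beta=3-\sqrt2,$$
and we often use that $1<2\beta<3/2$. For a one-homogeneous function $\Psi$ we let
$$\M_\Psi(G)=\operatorname{div}\big(\nabla\Psi(\nabla G)\big)=\Psi_{ij}(\nabla G)G_{ij}.$$
This is the anisotropic mean curvature of the level sets of $G$.

\subsection{A Borderline Integrand}
Let $\phi_0$ be a smooth even function on $[-1,1]$ with $\phi_0''>0$ that agrees on $[1/2,1]$ with a multiple of $(1+p^9)^{1/9}$. We normalize it so that $\phi_0''(1)=1$. Then $\phi_0(1)=1/2$ and $\phi_0'(1)=1/4$.

Given a smooth even $\phi$ with $\phi''>0$ that agrees with $\phi_0$ near $1$, we define
$$\Psi(x,y)=\Psi(y,x)=|y|\,\phi(|x|/|y|)\quad\text{for }|x|\le|y|.$$
At a unit vector with $|x|/|y|=p\le 1$, the tangential eigenvalues of $D^2\Psi$ are
\begin{equation}\label{Eig}
(1+p^2)^{3/2}\phi'',\qquad(1+p^2)^{1/2}\phi'/p,\qquad(1+p^2)^{1/2}(\phi-p\phi').
\end{equation}
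The last two correspond to rotations of $x$ and of $y$. All three are positive, so $\Psi$ is uniformly elliptic.

The hypersurface $\Lambda=\{|y|=\sigma(|x|)\}$ is critical for $A_\Psi$ when
\begin{equation}\label{ODE}
\big(\tau\sigma\phi'(\sigma')\big)'=\tau\phi(\sigma').
\end{equation}
As in \cite{MY1} we take the solution with $\sigma(0)=1$ and $\sigma'(0)=0$. It exists for small $\tau$ by a contraction argument applied to the integrated equation, and $\Lambda$ is smooth by elliptic regularity. In the variables $s=\log\tau$, $m=\sigma/\tau$, $p=\sigma'$ the equation is
\begin{equation}\label{Sys}
\dot m=p-m,\qquad\dot p=\frac{(\phi-p\phi')/m-\phi'}{\phi''}.
\end{equation}
For $\phi=\phi_0$ and $p\ge1/2$, the second equation reads
$$\dot p=\tfrac18(1+p^9)\big(p^{-7}m^{-1}-p\big).$$
The linearization of this analytic system at $(1,1)$ is a Jordan block with eigenvalue $-3/2$. There are no resonances, so Poincar\'e's linearization theorem \cite[Chapter 5]{Ar} gives analytic coordinates near $(1,1)$,
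$$a=(m-1)+\dots,\qquad b=\tfrac12(m-1)+(p-1)+\dots,$$
in which
\begin{equation}\label{Lin}
\dot a=-\tfrac32a+b,\qquad\dot b=-\tfrac32b.
\end{equation}
The dots stand for terms of order two and higher.

\begin{lem}\label{Base}
For $\phi=\phi_0$ the solution exists for all $s$, satisfies $0<p<1<m$, and tends to $(1,1)$. For large $s$ we have $b=b_0e^{-3s/2}$ and $a=(a_0+b_0s)e^{-3s/2}$, with $b_0>0$.
\end{lem}

\begin{proof}
Integrating \eqref{ODE} gives $m\phi_0'(p)\ge\phi_0(0)/2$. Since $\phi_0'(1/2)\le2^{-8}\phi_0(1/2)$, we have $p>0$, and $m>100$ as long as $p\le1/2$. During this time $m\le1/\tau+1/2$. Hence $p$ reaches $1/2$, and when it first does, $\dot p\ge0$ gives $m\le256$. The solution then lies in
$$\{1/2\le p<1,\ p^{-2}<m\le256\}.$$
This region is invariant. Indeed, $\dot m<0$ in it, $\dot p<0$ when $p=1<m$, and $\dot p>0$ when $p=1/2$ and $m<256$. Where $D:=p-m^{-1/2}$ vanishes we have
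$$\dot D=\frac{1-p^3}{8p^5}\big[(1+p^9)(1+p^3)-4p^6\big]>0.$$
Since $\dot m\le1-m$, the solution tends to $(1,1)$ exponentially. The last display also gives $\dot D\ge(-\frac32-C(m-1))D$, so $D\ge ce^{-3s/2}$. Finally $D=b+O((m-1)^2)$, and the lemma follows from \eqref{Lin}.
\end{proof}

\subsection{Removing the Logarithm}
Fix a nonnegative, nonzero $\chi\in C_c^\infty((1,2))$. For small $\epsilon,\delta>0$ let
$$\phi(p)=\phi_0(p)-\epsilon\delta^2\chi\big((1-|p|)/\delta\big).$$
Let $s_0$ be the first time at which the solution in Lemma \ref{Base} satisfies $1-p=2\delta$. The perturbation has no effect before that time, and $s_0\to\infty$ as $\delta\to0$.

\begin{prop}\label{Wprop}
For each small $\delta$ there is $\epsilon$, comparable to $1/s_0$, with the following property. There is a function $W\in C^\infty(\R^4\setminus\{0\})$, homogeneous of degree $3/2$, such that
$$\nabla W\ne0,\qquad\M_\Psi(W)=0,\qquad W(y,x)=-W(x,y),\qquad\Lambda=\{W=1\}.$$
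\end{prop}

\begin{proof}
Consider $0\le\epsilon\le C/s_0$, and let $o(1)$ denote quantities that tend to zero with $\delta$, uniformly in $\epsilon$. At time $s_0$ we have $a=4\delta(1+o(1))$ and $b=4\delta s_0^{-1}(1+o(1))$. After magnification by $1/\delta$ around $(1,1)$, the system \eqref{Sys} converges to its unperturbed linearization. So on $[s_0,s_0+1]$,
\begin{equation}\label{Window}
(m-1,\,1-p)=\delta\,(2t+o(1),\,t+o(1)),\qquad t:=2e^{-3(s-s_0)/2}.
\end{equation}
On this interval the perturbation changes the second component of the vector field by $\epsilon\delta\big(\frac32t\chi''(t)-2\chi'(t)+o(1)\big)$. Hence
\begin{align*}
e^{3/2}b(s_0+1)-b(s_0)&=\tfrac43\epsilon\delta\Big(\int\big(\tfrac32t^{-1}\chi''-2t^{-2}\chi'\big)\,dt+o(1)\Big)\\
&=-\tfrac43\epsilon\delta\Big(\int t^{-3}\chi\,dt+o(1)\Big).
\end{align*}
By continuity, $b(s_0+1)=0$ for some $\epsilon$ comparable to $1/s_0$. At time $s_0+1$ we have $1-p<\delta$. From then on the solution follows the unperturbed system along $\{b=0\}$.

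We have $p<1<m$ at all times, so the dilations of $\Lambda$ foliate $\{|y|>|x|\}$ smoothly. We define $W$ there by homogeneity, and on the other side by odd reflection. It remains to check its behavior along $C_{11}$.

On the curve $\{b=0\}$ the coordinate $a$ is an analytic function $a(m)$ with $a'(1)=1$. Near the cone and on the side $\{|y|>|x|\}$, the function $W$ is a multiple of $\tilde W=|x|^{3/2}a(|y|/|x|)$. On both sides of the cone, the level sets of $\tilde W$ are the solutions of the unperturbed equation that have no logarithmic term. That equation is symmetric in $x$ and $y$, so on each side $\tilde W(y,x)$ is a constant multiple of $\tilde W(x,y)$. Comparing gradients on the cone shows that the constant is $-1$. Thus $W$ is a multiple of $\tilde W$ in a full conical neighborhood of $C_{11}\setminus\{0\}$.
\end{proof}

\subsection{Linearized Equation}
The linearization of $\M_\Psi$ at $W$ is
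$$\cL f=\operatorname{div}\big(D^2\Psi(\nabla W)\nabla f\big).$$
Since $D^2\Psi(\nabla W)\nabla W=0$, this operator acts on each level set of $W$. There it is elliptic, and symmetric with respect to $dA_W=dA/|\nabla W|$. Moreover, $\cL f=0$ if and only if $f/|\nabla W|$ is a Jacobi field. On $\Lambda$ we have $1/|\nabla W|=\frac23X\cdot\nu$.

We use the coordinate $\ell=\log r$ along the profile curve. For $f=h(\ell)\cos k\alpha$,
\begin{equation}\label{Sep}
\cL f\,dA_W=c_*\big[(Ph')'-k^2Vh\big]\cos k\alpha\;d\ell\,d\alpha_1\,d\alpha_2,
\end{equation}
where $P,V$ are positive functions of $\ell$. By \eqref{Eig}, we can choose the constant $c_*>0$ so that $P=1$ and $V=\beta^2$ on $C_{11}$. Since $W$ is smooth across the cone, these values are correct on $\Lambda$ up to $O(r^{-3/2})$. In particular, the function
$$\psi_0=2(x\cdot y)\,r^{\beta-2},$$
which equals $r^\beta\cos\alpha$ on $C_{11}$, solves $\cL\psi_0=0$ there.

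For each $k\ge1$ there is a smooth solution $h_k\cos k\alpha$ of $\cL f=0$ on $\Lambda$ with $h_k,h_k'>0$ for $r\ge2$. To find it, solve the Dirichlet problem on $\Lambda\cap B_2$ with data $\cos k\alpha$. Green's formula gives $h_k'>0$ on the boundary, and we continue the solution using \eqref{Sep}.

\begin{lem}\label{Scatter}
If $\delta$ is small, then a positive multiple $h$ of $h_1$ satisfies
$$h=r^\beta+O(r^{-\beta}),\qquad\lim_{\ell\to\infty}\big(Ph'^2-Vh^2\big)<0.$$
\end{lem}

\begin{proof}
Let $j=h_1\,X\cdot\nu$. Then $j\cos\alpha$ lies in the kernel of the Jacobi operator
$$\operatorname{div}_\Lambda\big(D^2\Psi(\nu)\nabla\,\cdot\,\big)+\operatorname{tr}\big(D^2\Psi(\nu)\,\mathrm{II}^2\big).$$
For $\ell\ge1$ the quantities $m-1$, $1-p$ and $\dot p$ are $O(\ell e^{-3\ell/2})$, uniformly in $\delta$. Using \eqref{Eig} we obtain
$$(r\hat Pj')'=r\hat Vj,\qquad\hat P=1-\epsilon\chi''\Big(\frac{1-p}\delta\Big)+O(\ell e^{-3\ell/2}),\qquad\hat V=\frac14+O(\ell e^{-3\ell/2}),$$
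again uniformly in $\delta$. The limiting equation has the solutions $r^{\beta_0}$ and $r^{-1-\beta_0}$, where $\beta_0=\beta-1/2>0$.

Let $\ell_0=s_0+O(1)$ be the value of $\ell$ at time $s_0$. For $\ell\le\ell_0$, the function $j$ agrees with the one constructed in the same way from $\phi_0$. The latter is at least $cr^{-1/2}$, so it is asymptotic to a positive multiple of $r^{\beta_0}$. We normalize this multiple to be $1$. The deviations of $\hat P$ and $\hat V$ from their limits are $o(1)$ in $L^1\cap L^\infty(\ell_0,\infty)$ as $\delta\to0$. Gronwall's inequality therefore gives, uniformly for $\ell\ge\ell_0$,
$$j=(1+o(1))r^{\beta_0},\qquad j'=(\beta_0+o(1))r^{\beta_0}.$$

Let $B=r^{1+\beta_0}(\hat Pj'-\beta_0j)$. Since $\beta_0(1+\beta_0)=1/4$,
$$B'=r^{1+\beta_0}\big[\beta_0(\hat P-1)j'+(\hat V-\tfrac14)j\big].$$
The function $\ell e^{(2\beta-3/2)\ell}$ is integrable. Using \eqref{Window} we conclude that
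$$B(\infty)=O(1)-c\,\epsilon\,e^{2\beta\ell_0}\Big(\int\chi''(t)\,t^{-1-4\beta/3}\,dt+o(1)\Big),\qquad c>0.$$
Two integrations by parts show that the integral is positive. Since $\epsilon e^{2\beta\ell_0}\to\infty$, we have $B(\infty)<0$ for small $\delta$.

Fix such a $\delta$. As $r\to\infty$ we have $\hat P=1+O(r^{-3/2})$ and $X\cdot\nu=cr^{-1/2}(1+O(r^{-3/2}))$, and these expansions can be differentiated. Normalize $h$ so that $r^{-\beta}h\to1$. Because $2\beta<3/2$, the quantity $r^\beta(h'-\beta h)$ tends to a positive multiple of $B(\infty)$. Both assertions follow.
\end{proof}

From now on $\delta$ and $\Psi$ are fixed, and constants may depend on them. We write $f\in S^\mu$ if $|D^if|\le C_ir^{\mu-i}$ for all $i\ge 0$. The leaf $\Lambda$ has a tubular neighborhood of width $cr$. Hence a function of class $S^\mu$ on $\Lambda$ extends to a function of class $S^\mu$ on $\R^4$ that vanishes near the origin. By Lemma \ref{Scatter} and elliptic estimates, $h\cos\alpha-\psi_0\in S^0$ on $\Lambda$. We let $\psi_1$ be such an extension of it, and we put
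$$\psi=\psi_0+\psi_1,\qquad\text{so that}\quad\cL\psi=0\text{ on }\Lambda.$$

\subsection{The Effect of the Twist}
We say that a function $k$ has size $\theta$ at a point if $|k|+r|\nabla k|+r^2|D^2k|\le C\theta r^{3/2}$ there. For small $\theta$, Taylor's theorem and homogeneity give
\begin{equation}\label{Taylor}
\M_\Psi(W-k)=-\cL k+Q(k,k)+O(\theta^3/r).
\end{equation}
Here $Q$ is bilinear, and $|Q(k,k')|\le C\theta\theta'/r$ if $k'$ has size $\theta'$. In the neighborhood $\{|W-1|\le cr^{3/2}\}$ of $\Lambda$ we can write $\cL\psi=(W-1)N_0$ with $N_0\in S^{\beta-4}$. We define
$$N=Q(\psi,\psi)-\psi N_0\in S^{2\beta-4}.$$
Then the twisted leaf $\{W-q\psi=1\}$ has anisotropic mean curvature $q^2N+O(q^3)$ on compact sets. By symmetry, $N$ contains only the modes $1$ and $\cos2\alpha$ on $\Lambda$. It is integrable, because $dA_W$ is comparable to $r^{5/2}\,d\ell\,d\alpha_1\,d\alpha_2$ at infinity.

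\begin{prop}\label{Sign}
We have $\int_\Lambda N\,dA_W<0$.
\end{prop}

\begin{proof}
Let $\zeta$ be a standard radial cutoff that equals $1$ in $B_R$ and is supported in $B_{2R}$. Put $G=W-q\psi$, $dA_G=dA/|\nabla G|$ and $Y=\nabla\Psi(\nabla G)-\nabla\Psi(\nabla W)$. Then $\operatorname{div}Y=\M_\Psi(G)$. The divergence theorem and the coarea formula give
$$\frac d{dt}\Big|_{t=1}\int_{\{G=t\}}\zeta\,Y\cdot\nabla G\,dA_G=\int_{\{G=1\}}\zeta\,\M_\Psi(G)\,dA_G+\int_{\{G=1\}}Y\cdot\nabla\zeta\,dA_G.$$
We compare the coefficients of $q^2$. After rescaling, the last integral is $R^{3/2}$ times a function of $qR^{\beta-3/2}$ with uniformly bounded derivatives near $0$. It therefore contributes $O(R^{2\beta-3/2})$. Write $e(f,g)=D^2\Psi(\nabla W)\nabla f\cdot\nabla g$. Then $Y\cdot\nabla G=\frac12q^2e(\psi,\psi)+O(q^3)$, so
$$2\int_\Lambda\zeta N\,dA_W=\frac d{dt}\Big|_{t=1}\int_{\{W=t\}}\zeta\,e(\psi,\psi)\,dA_W+O(R^{2\beta-3/2}).$$
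We have $\{W=t\}=t^{2/3}\Lambda$, and the Dirichlet form $\int e\,dA_W$ is invariant under dilations. The derivative on the right is thus $2/3$ times
\begin{align*}
&\int_\Lambda\big[(X\cdot\nabla\zeta)\,e(\psi,\psi)+2\zeta\,e(\psi,X\cdot\nabla\psi)\big]\,dA_W\\
&\qquad=\int_\Lambda\big[(X\cdot\nabla\zeta)\,e(\psi,\psi)-2(X\cdot\nabla\psi)\,e(\psi,\zeta)\big]\,dA_W,
\end{align*}
where we used $\cL\psi=0$. On $\Lambda$ we have $X\cdot\nabla\psi=h'\cos\alpha+O(r^{\beta-3/2})$. By \eqref{Sep}, the last integral equals
$$-2\pi^2c_*\int\frac{d\zeta}{d\ell}\,\big(Ph'^2-Vh^2\big)\,d\ell+O(R^{2\beta-3/2}).$$
We let $R\to\infty$ and apply Lemma \ref{Scatter}.
\end{proof}

\section{Choice of Integrand}\label{Int}
We call a function of $(x,y,z)\in\R^5$ symmetric if it depends only on $|x|,|y|,|z|$ and is invariant under exchanging $x$ and $y$. Let $\Phi$ be any symmetric, uniformly elliptic integrand with $\Phi(\cdot,0)=\Psi$. The construction in \cite[Section 3]{MY2} provides one.

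Let $\Theta\ge0$ be symmetric, one-homogeneous and smooth away from $0$. We require that $\Theta$ vanish near the unit normals of $C_{11}\times\R$, and that $\Theta(\cdot,0)\not\equiv0$. For small $\eta\ge0$ we set
$$\Phi_\eta=\Phi+\eta\Theta,\qquad\Psi_\eta=\Phi_\eta(\cdot,0),\qquad N_1=\M_{\Theta(\cdot,0)}(W).$$
The function $N_1$ has compact support on $\Lambda$. The first variation under dilations gives
\begin{equation}\label{Sign1}
\int_\Lambda N_1\,dA_W=\frac23\int_\Lambda N_1\,X\cdot\nu\,dA=2\int_\Lambda\Theta(\nu,0)\,dA>0.
\end{equation}

By a solution we mean a smooth function whose graph is critical for $A_{\Phi_\eta}$. By calibration, the subgraph of a solution in a ball is a minimizing set in the cylinder over that ball. The boundary of a minimizing set always means the support of its perimeter measure. We use the following known facts.

\begin{enumerate}
\item[(F1)] The Dirichlet problem in a ball with continuous data has a unique solution. Locally uniformly bounded sequences of solutions have smoothly convergent subsequences. See \cite[Section 5]{S1}, as applied in \cite[Section 5]{MY2}.
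\item[(F2)] A sequence of minimizing sets, for convergent integrands, has a subsequence that converges in $L^1_{loc}$ to a minimizing set. The boundaries converge locally in the Hausdorff sense \cite[Theorem 2.9]{DM}.
\item[(F3)] Near regular points of the limit, the boundaries converge smoothly and with multiplicity one. The singular set of a minimizing boundary in $\R^4$ has zero $\mathcal H^1$ measure \cite{ASS}.
\item[(F4)] If the boundary of a minimizing set in $\R^{n+1}$ is nonempty and lies in a half-space, then the set is a half-space \cite{Y2}. This is needed only for Theorem \ref{Second}.
\end{enumerate}

We also use the maximum principle in the following form. Suppose that the restriction of $G$ to the graph of a solution has a local maximum at a point where $\nabla G\ne0$. Then $\M_{\Phi_\eta}(G)\le0$ at that point. The opposite inequality holds at a local minimum. Orientations play no role, since $\Phi_\eta$ is even.

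\section{Super and Sub Solutions}\label{Bar}
We measure the position of a graph relative to the twisted cone using
$$F=W-\psi_0,\qquad\omega(t)=\big(\log(3+t)\big)^{3/(2\gamma)}.$$
Note that $1/2<3/(2\gamma)<1$.

\subsection{Corrected Leaves}
Given constants $e_1,e_2$, we solve on $\Lambda$ the equations
$$\cL f_1=N-e_1r^{2\beta-4},\qquad\cL f_2=N_1-e_2r^{-3},\qquad\cL f_3=r^{-1/2}.$$
We first solve them on $\Lambda\cap B_2$ with zero boundary data, and then continue each mode using \eqref{Sep}. The mode $\cos2\alpha$ of $f_1$ becomes bounded after we subtract a multiple of the growing solution $h_2\cos2\alpha$. The invariant modes are found by integrating twice. We obtain $f_3\in S^2$ and
$$f_i-\mu_i\log r\in S^0,\qquad\mu_i=\frac1{4\pi^2c_*}\int_\Lambda\cL f_i\,dA_W,\qquad i=1,2.$$
We extend the $f_i$ to $\R^4$ so that they vanish near the origin and satisfy the same bounds for $r\ge1$.

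\begin{lem}\label{Static}
Let $q,\eta,\kappa\ge0$ and $k=q\psi+q^2f_1+\eta f_2-\kappa f_3$. Suppose that $W=1+k$ at a point where $q,\eta,\kappa r^2\le\theta$, with $\theta$ small. Then at this point $r\ge c$, and
\begin{align*}
\M_{\Psi_\eta}(W-k)&=e_1q^2r^{2\beta-4}+e_2\eta r^{-3}+\kappa r^{-1/2}\\
&\quad+O(\theta)\big(q^2r^{2\beta-4}+\eta r^{-3}+\kappa r^{-1/2}\big).
\end{align*}
\end{lem}

\begin{proof}
The identity $W=1+k$ forces $r\ge c$. The functions $q\psi$ and $k-q\psi$ have sizes
$$\theta_1=qr^{\beta-3/2},\qquad\theta_2=\kappa r^{1/2}+(q^2+\eta)r^{-3/2}\log(3+r),$$
both of which are $O(\theta)$. The point is within distance $C(\theta_1+\theta_2)r$ of $\Lambda$. Hence the equations for the $f_i$ give $\cL(k-q\psi)$ at this point up to an error $C(\theta_1+\theta_2)\theta_2/r$. We also have
$$q\cL\psi=qkN_0=q^2\psi N_0+O(\theta_1\theta_2/r).$$
By \eqref{Taylor} and the definition of $N$,
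$$\M_\Psi(W-k)=e_1q^2r^{2\beta-4}+\eta(e_2r^{-3}-N_1)+\kappa r^{-1/2}+O\Big(\frac{\theta_1^3+\theta_1\theta_2+\theta_2^2}r\Big).$$
The error is of the stated form, because $\theta_1^2/r=q^2r^{2\beta-4}$ and
$$r^{\beta-4}\log(3+r)+r^{-4}\log^2(3+r)\le Cr^{-3}\le Cr^{2\beta-4}.$$
Finally, $\M_{\Theta(\cdot,0)}(W-k)-N_1$ is $O(\theta)$, and it vanishes at our point unless $r\le C$.
\end{proof}

\subsection{Stacking the Leaves}
For $\lambda\ge1$ we put
$$d=\lambda^{2/3},\qquad q=d^{\beta-3/2},$$
so that $q^2=\lambda^{-2\gamma/3}$ and $F(dX)=\lambda(W-q\psi_0)(X)$. Given a vertical length scale $L$, we define
$$g(X,\lambda)=\lambda\Big[1+q\psi_1+q^2f_1+\eta f_2-K\frac{d^2}{L^2}f_3\Big](X/d).$$
We use three choices of the parameters.
\begin{itemize}
\item For $\overline g$, we take $e_1=1$, $e_2>0$ such that $\mu_2=0$, and $K$ large.
\item For $\hat g$, we take $e_1=1$, $e_2>0$ such that $\mu_2>0$, and $K=0$.
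\item For $\underline g$, we take $e_1<0$ such that $\mu_1<0$, and $\eta=K=0$.
\end{itemize}
These choices are possible by \eqref{Sign1} and Proposition \ref{Sign}.

\begin{prop}\label{Barriers}
There are large constants $K,\lambda_0,\rho_0$ and small constants $\eta_0,\delta_0>0$ with the following properties. Let $0\le\eta\le\eta_0$, and let $\lambda(z)\ge\lambda_0$ satisfy $|\lambda'|\le\lambda/L$ and $|\lambda''|\le\lambda/L^2$. Put $G(X,z)=F(X)-g(X,\lambda(z))$. At the zeros of $G$ with $|X|\le\rho$ we have:
\begin{enumerate}
\item[(i)] $\M_{\Phi_\eta}(G)>0$ if $g=\overline g$, $\rho\le\delta_0L$ and $\lambda\ge\lambda_0\omega(L)$;
\item[(ii)] $\M_{\Phi_\eta}(G)>0$ if $g=\hat g$, $\rho\ge\rho_0$ and $L\ge\rho^2$;
\item[(iii)] $\M_\Phi(G)<0$ if $g=\underline g$, $\rho\ge\rho_0$ and $L\ge\rho^2$.
\end{enumerate}
In each case $|X|\ge c\lambda^{2/3}$ and $\nabla_XG\ne0$ at these zeros. In case (i) we also have $\lambda/2\le\overline g\le2\lambda$ throughout $\overline{B_\rho}$.
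\end{prop}

\begin{proof}
In case (i),
$$|\overline g/\lambda-1|\le C\big(q+q^2\log(3+L)+\eta+K\delta_0^2\big),\qquad q^2\log(3+L)\le\lambda_0^{-2\gamma/3}.$$
We choose $\delta_0$ after $K$, so that $K\delta_0^2$ is small. This proves the last assertion.

Fix a zero of $G$, and let $\lambda,d,q$ take their values at that point. Rescale $X$ and $z$ by $1/d$, and divide $G$ by $\lambda$. On the horizontal slice through the point, $G$ becomes $W-1-k$, where $k$ is as in Lemma \ref{Static} with $\kappa=Kd^2/L^2$. In case (i) we have $\kappa r^2\le K\delta_0^2$. So in all cases the lemma applies with $\theta$ as small as we wish. In particular $r\ge c$, $|\nabla_XG|\ge cr^{1/2}$ and $|D_X^2G|\le Cr^{-1/2}$.

Let $T=1$ in case (i), and $T=\log(3+\rho)$ in the other cases. Differentiating the formula for $g$ gives, in the rescaled variables,
$$|G_z|\le CT\frac dL,\qquad|\nabla_XG_z|\le\frac Cr\,\frac dL,\qquad|G_{zz}|\le CT\frac{d^2}{L^2},$$
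with $C$ independent of $K$. Since $\Phi_\eta$ is even in its last variable,
\begin{align*}
|\M_{\Phi_\eta}(G)-\M_{\Psi_\eta}(W-k)|&\le C\Big(\frac{G_z^2|D_X^2G|}{|\nabla_XG|^3}+\frac{|G_z||\nabla_XG_z|}{|\nabla_XG|^2}+\frac{|G_{zz}|}{|\nabla_XG|}\Big)\\
&\le CT^2\frac{d^2}{L^2}\,r^{-1/2}.
\end{align*}
In case (i) this is at most $\frac14\kappa r^{-1/2}$ once $K$ is large. In the other cases $cd\le dr\le\rho$, so its ratio to $q^2r^{2\beta-4}$ is at most
$$CT^2L^{-2}d^{5-2\beta}r^{7/2-2\beta}\le CT^2\rho^{1-2\beta}.$$
This is small for $\rho\ge\rho_0$. The signs now follow from Lemma \ref{Static}.
\end{proof}

\subsection{Nonexistence of One-Sided Minimizers}
In this subsection $\eta=0$. Since $\mu_1<0$ and $2\gamma/3>1$, we have
$$\partial_\lambda\underline g=1+O(q)+(1-2\gamma/3)\,\mu_1\,q^2\log^+(r/d)\ge1/2$$
for $\lambda\ge\lambda_0$, after increasing $\lambda_0$. The identity $F(X)=\underline g(X,v(X))$ therefore defines a smooth function $v>\lambda_0$ on $\{F>\underline g(\cdot,\lambda_0)\}$. We put $v=\lambda_0$ elsewhere. Part (iii) of Proposition \ref{Barriers}, with $\lambda$ constant, and implicit differentiation show that on $\{v>\lambda_0\}$,
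\begin{equation}\label{v1}
\M_\Psi(v)<0,\qquad v\le Cr^{3/2},\qquad|\nabla v|\le Cr^{1/2},\qquad\frac{\nabla v}{|\nabla v|}=\frac{\nabla W}{|\nabla W|}+O(r^{\beta-3/2}).
\end{equation}
Moreover, for each $C_0$ there is $c_0>0$ such that, for large $r$,
\begin{equation}\label{v2}
F(X)\ge-C_0\omega(r)\quad\Longrightarrow\quad v(X)>c_0\omega(r).
\end{equation}
Indeed, $\omega^{2\gamma/3}=\log(3+r)$. So for fixed $c_0$ and large $r$,
$$\underline g(X,c_0\omega(r))\le\big(2c_0-\tfrac12|\mu_1|c_0^{1-2\gamma/3}\big)\omega(r),$$
and the factor in parentheses tends to $-\infty$ as $c_0\to0$.

\begin{prop}\label{NoMin}
If $E\subset\R^4$ minimizes $A_\Psi$ and $E\subset\{F\ge-C_0\omega(r)\}$ for some $C_0$, then $|E|=0$.
\end{prop}

\begin{proof}
Suppose not. Then $\partial E\ne\emptyset$. Let $\nu$ be the inner normal of $E$, and put $n=\nabla v/|\nabla v|$ and $\xi=\nabla\Psi(n)$. By \eqref{v2}, the set $E\cap\{v\le t\}$ is bounded for each $t$. Comparing $E$ with $E\cap\{v>t\}$ gives, for almost every $t>\lambda_0$,
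$$\int_{\partial E\cap\{v<t\}}\Psi(\nu)\le\int_{E\cap\{v=t\}}\xi\cdot n.$$
Since $\operatorname{div}\xi<0$, for almost all $t>t_0>\lambda_0$ the right side is at most
$$\int_{\partial E\cap\{t_0<v<t\}}\xi\cdot\nu+\int_{E\cap\{v=t_0\}}\xi\cdot n.$$
Uniform ellipticity gives $\Psi(\nu)-\xi\cdot\nu\ge c|\nu-n|^2$. Letting $t\to\infty$ we obtain
\begin{equation}\label{Excess}
\int_{\partial E\setminus B_{R_0}}|\nu-n|^2\,dA<\infty
\end{equation}
for some $R_0$.

Let $E_\infty$ be any blow-down limit of $E$. By \eqref{Excess}, \eqref{v1} and lower semicontinuity, its inner normal is $\nabla W/|\nabla W|$ almost everywhere. The level sets of $W$ in $\R^4\setminus\{0\}$ are connected, so $E_\infty$ is a superlevel set of $W$. By (F2) we have $0\in\partial E_\infty$, hence $E_\infty=\{W>0\}$. By (F3), outside a ball $\partial E$ is a graph over $C_{11}$ whose slope tends to zero.

We can thus regard $v|_{\partial E}$ as a function of $(r,\alpha_1,\alpha_2)$. Its tangential gradient is at most $Cr^{1/2}|\nu-n|$. By \eqref{Excess}, $\int^\infty v_r^2\,r\,dr<\infty$ for almost every $(\alpha_1,\alpha_2)$. For such angles the Cauchy--Schwarz inequality gives $v\le C\sqrt{\log r}$. This contradicts \eqref{v2}, because $3/(2\gamma)>1/2$.
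\end{proof}

\section{Proofs of Theorems \ref{Main} and \ref{Second}}\label{Pf}
For $R\ge1$ and $0\le\eta\le\eta_0$, let $u_{R,\eta}$ be the solution for $\Phi_\eta$ in $B_R$ with
$$u_{R,\eta}=RF\quad\text{on }\partial B_R.$$
The map $\iota(x,y)=(y,-x)$ satisfies $F\circ\iota=-F$. By uniqueness, $u_{R,\eta}\circ\iota=-u_{R,\eta}$. Likewise, $u_{R,\eta}$ is invariant under rotating $x$ and $y$ by the same angle.

\subsection{A Uniform Estimate}

\begin{lem}\label{Tube}
Let $u=u_{R,\eta}$, $\rho\le R$, $L=\rho/\delta_0$ and $A\ge\lambda_0\omega(L)$. If $|F|\le A\cosh(u/L)$ on $\partial B_\rho$, then $|F|\le4A\cosh(u/L)$ in $B_\rho$.
\end{lem}

\begin{proof}
The inequality $F<\overline g(X,t\cosh(u/L))$ holds in $\overline{B_\rho}$ for large $t$, and on $\partial B_\rho$ for all $t>2A$. By Proposition \ref{Barriers}(i) and the maximum principle, it cannot first fail at an interior point as $t$ decreases to $2A$. This bounds $F$ from above. The lower bound follows by symmetry.
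\end{proof}

\begin{prop}\label{Apriori}
There is $C_0$, independent of $R$ and $\eta$, such that $u=u_{R,\eta}$ satisfies
\begin{equation}\label{Key}
|F|\le C_0\,\omega(r+|u|)\quad\text{in }B_R\cap\{|u|\le R\}.
\end{equation}
Moreover, $uF>0$ wherever $|F|>C_0\omega(r)$.
\end{prop}

\begin{proof}
Lemma \ref{Tube} with $\rho=R$ gives
\begin{equation}\label{Start}
|F|\le C\omega(R)\quad\text{where }|u|\le R.
\end{equation}
Suppose that \eqref{Key} fails for every $C_0$. Then there are solutions $u_i=u_{R_i,\eta_i}$ for which the maximum of $|F|/\omega(r+|u_i|)$ over $\overline{B_{R_i}}\cap\{|u_i|\le R_i\}$ tends to infinity. Let it be attained at $X_i$, and put
$$t_i=|X_i|+|u_i(X_i)|,\qquad A_i=|F(X_i)|,\qquad\rho_i=t_i^2.$$
Then $t_i\to\infty$, $A_i/\omega(t_i)\to\infty$ and $A_i\le C\rho_i^{3/4}$. Since $\omega(2\rho_i^2)\le C\omega(t_i)$, the bound \eqref{Start} forces $R_i\ge\rho_i^2$ for large $i$. By the choice of $X_i$,
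\begin{equation}\label{Bdd}
|F|\le CA_i\quad\text{where }r\le\rho_i^2\text{ and }|u_i|\le\rho_i^2.
\end{equation}

Rescale the subgraphs by $1/\rho_i$ and pass to a limit. By \eqref{Bdd} the boundary of the limit lies in $C_{11}\times\R$. The map $(X,z)\mapsto(\iota X,-z)$ exchanges the limit with its complement, so the limit is one side of this cylinder. By (F3), the rescaled graphs converge smoothly to the cylinder away from $\{X=0\}$. In the coordinates $(r,\alpha_1,\alpha_2,z)$ we write them as $\{W=w_i\}$.

In the same way, the rescaling of $\{F=0\}\times\R$ is $\{W=w_i^0\}$, where $w_i^0=q_i\psi_0+O(q_i^2)$ and $q_i=\rho_i^{\beta-3/2}$. Because $\cL\psi_0=0$ on the cone, this hypersurface has anisotropic mean curvature $O(q_i^2)=o(\rho_i^{-3/2})$. Hence the functions
$$\rho_i^{3/2}A_i^{-1}(w_i-w_i^0)$$
solve linear elliptic equations whose coefficients converge smoothly and whose right sides tend to zero. Up to a factor $1+o(1)$, they are the values of $F/A_i$ on the graphs. By \eqref{Bdd}, a subsequence converges locally uniformly to a bounded solution of
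$$f_{rr}+\frac1rf_r+\frac1{4r^2}(f_{\alpha_1\alpha_1}+f_{\alpha_2\alpha_2})+cf_{zz}=0,\qquad r>0,\ z\in\R,$$
where $c>0$. It satisfies $f(\iota X,-z)=-f(X,z)$.

We claim that $f=0$. After a dilation in $z$, the angular average of $f$ is a bounded harmonic function on the complement of a line in $\R^3$. It is therefore constant, and it vanishes by symmetry. Next consider a Fourier coefficient of $f$ with nonzero frequency $k\in\mathbb Z^2$. The maximum principle for bounded solutions in the strips $\{1/J<r<J\}$, with $J$ large, bounds it by every positive multiple of $r^{|k|/2}+r^{-|k|/2}$. So it vanishes too.

It follows that, for some $\epsilon_i\to0$,
$$|F|\le\epsilon_iA_i\cosh(\delta_0u_i/\rho_i)\quad\text{on }\partial B_{\rho_i}.$$
Here we use the claim where $|u_i|/\rho_i$ is bounded, \eqref{Bdd} where $\rho_i\ll|u_i|\le\rho_i^2$, and $|F|\le C\rho_i^{3/2}$ where $|u_i|>\rho_i^2$. Lemma \ref{Tube}, evaluated at $X_i$, gives $A_i\le C(\epsilon_iA_i+\omega(t_i))$. This is a contradiction, and \eqref{Key} is proved.

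By \eqref{Key}, $u$ does not vanish in $\{|F|>C_0\omega(r)\}$. If $C_0$ is large then $r$ is large in this set. There $|\nabla F|\ge cr^{1/2}$, so $F/\omega(r)$ has no critical points. Thus each component of the set in $B_R$ reaches a point of $\partial B_R$, where $u=RF$.
\end{proof}

\subsection{Passing to the Limit}
Let $R_i\to\infty$ and $\eta_i\to\eta$, and write $u_i=u_{R_i,\eta_i}$. By (F2), along a subsequence the subgraphs converge to a minimizing set
$$U=\{z<u(X)\},\qquad u:\R^4\to[-\infty,\infty].$$
Thus $u$ is a generalized solution in the sense of Miranda \cite{Mi}. The downward translates of $U$ converge to $\{u=\infty\}\times\R$. The upward translates of its complement converge to $\{u=-\infty\}\times\R$. Hence the sets $E_\pm=\{u=\pm\infty\}$ minimize $A_{\Psi_\eta}$. We replace them by the closures of their sets of density one.

Let $B$ be a closed ball disjoint from $E_+\cup E_-$. By (F2) applied to these translates, over a neighborhood of $B$ the set $U$ contains all sufficiently low points and no sufficiently high points. By (F2) applied to the subgraphs, the $u_i$ are uniformly bounded on $B$. By (F1),
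\begin{equation}\label{Conv}
u_i\to u\text{ smoothly on compact subsets of }\R^4\setminus(E_+\cup E_-).
\end{equation}
The last part of Proposition \ref{Apriori} gives $E_+\subset\{F\ge-C_0\omega(r)\}$. Since $E_-=\iota(E_+)$, Proposition \ref{NoMin} shows that
\begin{equation}\label{Empty}
E_+=E_-=\emptyset\quad\text{if }\eta=0.
\end{equation}

\begin{proof}[{\bf Proof of Theorem \ref{Main}}]
Take $\eta_i=0$. By \eqref{Conv} and \eqref{Empty}, $u$ is a smooth entire solution. It satisfies $u\circ\iota=-u$, so $\sup_{B_r}u=-\inf_{B_r}u$. Passing to the limit in \eqref{Key} gives
\begin{equation}\label{Pointwise}
\log(3+r+|u|)\ge c|F|^{2\gamma/3}.
\end{equation}
On $\{x=0\}$ we have $F=r^{3/2}$, and the lower bound follows.

For the upper bound, note that $\{u>0\}\subset\{F\ge-C_0\omega(r)\}$. By \eqref{v2}, the set $\{u>0\}\cap\{v=\lambda_0\}$ is bounded. So there is $z_0>0$ such that $v>\lambda_0$ on $\{u\ge z_0\}$. Let $\vartheta$ be a smooth nondecreasing function that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For large $\rho$ put
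$$\lambda^t(z)=\lambda_0\exp\Big(t\,\vartheta\Big(\frac{z-z_0}{\rho^3}\Big)\Big),\qquad0\le t\le\log\frac{c_0\omega(\rho)}{\lambda_0}.$$
These functions satisfy the hypotheses of Proposition \ref{Barriers}(iii) with $L=\rho^2$. Consider the inequality
$$F>\underline g(X,\lambda^t(u))\quad\text{on }\{u\ge z_0\}\cap\overline{B_\rho}.$$
It holds for $t=0$. For every $t$ it holds where $u=z_0$, and by \eqref{v2} it holds on $\partial B_\rho$. The maximum principle excludes a first failure in the interior, so it holds for all $t$ in the given range.

Consequently $v>c_0\omega(\rho)$ on $\{u\ge z_0+\rho^3\}\cap B_\rho$. By \eqref{v1}, every point of this set satisfies $r\ge c(\log\rho)^{1/\gamma}$. Taking $\log\rho=Cr^\gamma$ gives $\sup_{B_r}u\le z_0+\exp(3Cr^\gamma)$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{Second}}]
The functions $u_{R,\eta}$ are uniformly bounded in $B_1$ for large $R$ and small $\eta$. Otherwise a sequence with $R_i\to\infty$ and $\eta_i\to0$ would contradict \eqref{Conv} and \eqref{Empty}. Fix such an $\eta>0$, and form the limit $u$ with $\eta_i=\eta$. Then $B_1$ is disjoint from $E_+\cup E_-$. Let $\Omega$ be the component of the complement of $E_+\cup E_-$ that contains $B_1$. By \eqref{Conv}, $u$ is a solution in $\Omega$.

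We first show that $\Omega\ne\R^4$. Since $\mu_2>0$ for $\hat g$, and $q\to0$ as $\lambda\to\infty$, there is $\lambda_*\ge\lambda_0$ depending on $\eta$ such that
$$\lambda\big(\tfrac12+c\eta\log^+(r/d)\big)\le\hat g(X,\lambda)\le C\lambda\log(3+r)\quad\text{for }\lambda\ge\lambda_*.$$
Let $\rho$ be large and $R_i\ge\rho^3$. By considering the cases $d\le\sqrt\rho$ and $d>\sqrt\rho$ we see that $\hat g\ge c\eta\log\rho$ on $\partial B_\rho$. We claim that for $t\ge\lambda_*$,
\begin{equation}\label{Trap}
F<\hat g\big(X,t\cosh(u_i/\rho^2)\big)
\end{equation}
on $\partial B_\rho$. Where $|u_i|\le\rho^3$, the estimate \eqref{Key} gives $F\le C\omega(\rho)=o(\log\rho)$. Where $|u_i|>\rho^3$, we have $F\le C\rho^{3/2}<\frac12\cosh\rho$. This proves the claim.

The inequality \eqref{Trap} holds throughout $B_\rho$ for large $t$. By Proposition \ref{Barriers}(ii) and the maximum principle it persists down to $t=\lambda_*$. Hence $|u_i|\ge\rho^2$ at the points of $B_\rho$ where $F>2C\lambda_*\log(3+r)$. Since $\rho$ is arbitrary, $|u_i|\to\infty$ on a nonempty open set. By \eqref{Conv}, $\Omega\ne\R^4$.

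It remains to show that $|u|\to\infty$ at $\partial\Omega$. The sets $E_\pm$ avoid the origin and are invariant under simultaneous rotations of $x$ and $y$. The singular sets of their boundaries are therefore unions of circles, and so they are empty by (F3).

Suppose that $X_j\in\Omega$ and $(X_j,u(X_j))\to(X,z)$, with $X\in\partial\Omega$ and $z$ finite. By symmetry we may assume that $X\in\partial E_+$. The set $U$ contains $E_+\times\R$, and both boundaries pass through $(X,z)$. By (F4), the blow-up limits of $U$ at this point are half-spaces, so $\partial U$ is smooth there by (F3). By the strong maximum principle, $\partial U$ agrees with $\partial E_+\times\R$ near $(X,z)$. This is impossible, since $X_j\notin E_+$.

The graph of $u$ over $\Omega$ is thus closed in $\R^5$, connected, and open in $\partial U$. It is therefore a complete component of $\partial U$.
\end{proof}

\section{Discussion}\label{Disc}

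\subsection{The Shape of the Examples}
By \eqref{Pointwise}, the solution in Theorem \ref{Main} grows superexponentially along every ray that does not lie in $C_{11}$. Its blow-down is nevertheless the cylinder $C_{11}\times\R$ with multiplicity one, as for the solutions in \cite{MY2}, which grow more slowly than $r^{3/2}$. The exponent $3-\sqrt2$ comes from the degree of the twisting Jacobi field. It does not depend on how $\Psi$ is extended symmetrically to $\R^5$.

\subsection{The Area Functional}
Our results do not settle the conjecture of Bombieri and Giusti for the area functional. The construction needs a minimizing cone that is neither strictly stable nor strictly minimizing, and we obtain one by adjusting the integrand. We know of no area-minimizing hypercone with these properties. Theorem \ref{Main} does show that a proof of the conjecture must use more than uniform ellipticity, evenness and the variational structure.

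\subsection{Faster Growth}
The rate in Theorem \ref{Main} is set by the quadratic term in Proposition \ref{Sign}. If the integral of that term vanished and a higher-order term had the same sign, one would expect a larger exponent. We do not know whether there is a single function that bounds the growth at infinity of all entire anisotropic minimal graphs over $\R^4$.

\end{document}
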